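# Weak convergence of dynamic contracting problems with frequent actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study principal–agent problems in which the agent acts $n$ times in a unit of time and his hidden actions may affect all future signals and payoffs. Under a quadratic mean differentiability condition on the signals, we prove that the principal's values converge to the value of the corresponding Brownian problem. The signals may be multidimensional, and the technology and payoffs may depend on the whole history. We apply the result to hidden savings and persistent effort with non-Gaussian noise, where the limit depends on the noise only through its Fisher information. In contrast to earlier convergence results, we need neither a first-order approach nor a recursive description of the optimal contract.

*AMS subject classifications.* Primary 91B41; secondary 60F17, 93E20.

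*Key words.* Moral hazard, frequent actions, hidden states, weak convergence.

## 1. Introduction

Let $Y$ be a $d$-dimensional signal which a principal and an agent observe on the time interval $[0,1]$. The agent takes hidden actions $\alpha_t$, and these determine the drift in $dY_t=\theta(t,Y,\alpha)\,dt+dW_t$. Here $W$ is a Brownian motion and $\theta$ may depend on the whole past of $Y$ and $\alpha$. The principal commits to a contract $\gamma$ based on $Y$. Let $J^A(\gamma,\alpha)$ and $J^P(\gamma,\alpha)$ be the expected payoffs of the agent and the principal. Her value $V_\infty$ is the supremum of $J^P(\gamma,\alpha)$ over pairs in which $\alpha$ maximizes $J^A(\gamma,\cdot)$ and gives the agent at least his reservation utility. Let $V_n$ be the value of the same problem when the agent acts $n$ times and each action produces one noisy signal. We prove that $V_n\to V_\infty$ when the likelihood ratios of the discrete signals have the Gaussian limit described by $Y$.

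Brownian contracting models have been standard since [12] and [22]; see [4] for a general theory. They are meant as idealizations of models with short periods, but the passage to the limit has been justified only in particular settings. Hellwig and Schmidt [11] obtained the model of [12] from multinomial models, and Biais, Mariotti, Plantin and Rochet [2] treated a risk-neutral model with binomial cash flows. Sadzik and Stacchetti [21] characterized the limit of a stationary model with general noise by an ordinary differential equation. They showed that the limit depends on details of the information structure which disappear from the limiting output. The recent preprint [20] studies discrete approximations of diffusion models. For some of them the values converge to the solution of the limiting Hamilton–Jacobi–Bellman equation, while for others the principal retains an informational advantage.

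These results rest on an explicit solution or on dynamic programming. As far as we know, convergence has remained open when the agent's past actions continue to matter. This happens with hidden savings and with persistent effort, which were studied in continuous time in [5, 13, 23]. After a deviation the agent's state differs from the one the principal expects. His continuation utility is then no longer a sufficient state variable [10], and local incentive constraints need not imply global ones [15]. Our theorem allows general history dependence of this kind.

There are two difficulties. First, approximation preserves the incentive constraint only up to a small error. We remove the error by giving the agent a small share of the principal's payoff, a device used in static problems in [7, 18]. Second, contracts may recommend rapidly oscillating actions and reward the corresponding pieces of the signal differently, so that their limit is not a function of $Y$. We describe the limit by a relaxed contract, with one Brownian motion for each recommendation. We then show that a relaxed contract can be implemented approximately in every model with short periods, including the Brownian one.

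The use of recommendations goes back to [19]. Relaxed controls and martingale measures are taken from [8, 9], and were used in [16] to prove existence of optimal randomized contracts. We also adapt two techniques which Aldous [1] developed for optimal stopping and Dolinsky [6, Lemmas 3.2 and 3.3] used for Dynkin games. One moves finitely valued decisions between models by means of continuous functionals. The other represents a weak limit of strategies as a mixture of ordinary strategies.

We work with a finite horizon and with a bonus that is bounded below and enters the agent's utility additively. Poisson limits, volatility control and exogenous private information are not covered.

Section 2 describes the models and states the theorems. Section 3 contains the auxiliary lemmas, and Section 4 completes the proofs. Section 5 treats hidden savings and persistent effort.

## 2. Preliminaries and main results

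Fix $d\in\mathbb N$, compact metric spaces $A,C,Z$, and a Borel set $\Theta\subset\{v\in\mathbb R^d:|v|\le\kappa\}$ which contains $0$. The models are indexed by $n\in\mathbb N\cup\{\infty\}$.

For $n<\infty$ we are given a Polish space $E_n$, a probability kernel $(\mu_n^v)_{v\in\Theta}$ on $E_n$, and a Borel map $S_n:E_n\to\mathbb R^d$. Put $\mu_n=\mu_n^0$, $\Omega_n=E_n^n$ and $P_n=\mu_n^{\otimes n}$. The coordinates $x_1,\dots,x_n$ are the *signals*, and $\mathcal F_t=\sigma(x_k:k\le nt)$. The points $k/n$ are *dates*, the intervals $((k-1)/n,k/n]$ are *periods*, and $[t]$ is the left endpoint of the period containing $t$. Set
$$Y_t=n^{-1/2}\sum_{k\le nt}S_n(x_k),$$
and let $\hat Y$ be the linear interpolation of $Y$ between dates.

For $n=\infty$, let $(\Omega_\infty,P_\infty)$ be the $d$-dimensional Wiener space with its usual filtration, and let $Y=\hat Y$ be the canonical process. Every $t$ is a date and $[t]=t$.

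**Assumption 2.1.** Under $\mu_n$ the vector $S_n$ has mean zero and identity covariance, and $\int|S_n|^2\mathbb I_{|S_n|>\varepsilon\sqrt n}\,d\mu_n\to0$ for every $\varepsilon>0$. Moreover,
$$\lim_{n\to\infty}n\sup_{v\in\Theta}\int\Big(\sqrt{d\mu_n^v}-\Big(1+\frac{v\cdot S_n}{2\sqrt n}\Big)\sqrt{d\mu_n}\Big)^2=0.\tag{2.1}$$

Condition (2.1) is Le Cam's differentiability in quadratic mean. It holds for the usual multinomial models, and for additive noise with finite Fisher information.

A *control* is a predictable process. For $n<\infty$ we require it to be constant on each period, where it is a function of the earlier signals. A *strategy* of the agent is an $A$-valued control $\alpha$. A *contract* $\gamma=(\pi,\sigma,\zeta,\xi)$ consists of:

- a $C$-valued control $\pi$ (wages and other running decisions);
- a date-valued stopping time $\sigma\le1$ (termination);
- an $\mathcal F_1$-measurable terminal decision $\zeta\in Z$;
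- an $\mathcal F_1$-measurable bonus $\xi\in[0,\infty)$, measured in units of the agent's utility.

The history of decisions is recorded by
$$\rho(dt,dc,da)=dt\,\delta_{\pi_t}(dc)\,\delta_{\alpha_t}(da).$$
It belongs to the space $\mathcal M$ of probability measures on $[0,1]\times C\times A$ with Lebesgue first marginal, which is compact in the weak topology. Its marginal on $[0,1]\times C$ is denoted by $\rho^C$.

The data of model $n$ are measurable functions
$$\theta_n(t,\omega,\rho,c,a)\in\Theta,\qquad f_n(\omega,\rho,\sigma,\zeta)\in\mathbb R,\qquad g_n(\omega,\rho^C,\sigma,\zeta)\in\mathbb R.$$
The function $\theta_n$ is nonanticipative: it is progressively measurable in $(t,\omega)$ and depends on $\rho$ only through its restriction to $[0,t]$. Note that $g_n$ involves only quantities which the principal observes. A pair $(\gamma,\alpha)$ defines the drift
$$\vartheta_t=\mathbb I_{t\le\sigma}\,\theta_n([t],\omega,\rho,\pi_t,\alpha_t)$$
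and a probability measure $Q$ on $\Omega_n$. For $n<\infty$, the conditional law of $x_k$ given the earlier signals is $\mu_n^{\vartheta_{k/n}}$. For $n=\infty$, the density $dQ/dP_\infty$ is the stochastic exponential of $\int\vartheta\cdot dY$. The payoffs are
$$J^A(\gamma,\alpha)=E^Q[f_n+\xi],\qquad J^P(\gamma,\alpha)=E^Q[g_n-\Phi(\xi)],$$
where $\Phi$ is the cost of the bonus.

**Assumption 2.2.** For every $\varepsilon>0$ there are bounded continuous functions $\theta(t,y,\rho,c,a)$, $f(y,\rho,\sigma,\zeta)$ and $g(y,\rho^C,\sigma,\zeta)$, with $y$ in the space of continuous paths, such that the following holds. The function $\theta$ is nonanticipative and $|\theta|\le\kappa$. For $n=\infty$ and all large $n$ there is an event of $P_n$-probability at least $1-\varepsilon$ on which $\theta_n,f_n,g_n$ differ by at most $\varepsilon$ from $\theta,f,g$ evaluated at $y=\hat Y$, for all values of the other arguments.

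The basic case is that in which the data of all models are the same continuous functions of $\hat Y$ and the other arguments. Hidden states are included through the dependence on $\rho$.

**Assumption 2.3.** The variables $f_n$ and $g_n$ under $Q$ are uniformly integrable over all $n$, $\gamma$ and $\alpha$. The function $\Phi:[0,\infty)\to[0,\infty)$ is continuous and nondecreasing, $\Phi(0)=0$, and $\Phi(x)/x\to\infty$ as $x\to\infty$.

Put $U(\gamma)=\sup_\alpha J^A(\gamma,\alpha)$. A strategy $\alpha$ is an *$\varepsilon$-response* to $\gamma$ if $J^A(\gamma,\alpha)\ge U(\gamma)-\varepsilon$. Fix a reservation utility $u_0\in\mathbb R$. Since best responses need not exist or be unique, we define two values:
$$\overline V_n=\sup_\gamma\lim_{\varepsilon\downarrow0}\sup_\alpha J^P(\gamma,\alpha),\qquad \underline V_n=\sup_\gamma\lim_{\varepsilon\downarrow0}\inf_\alpha J^P(\gamma,\alpha).$$
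Here $\gamma$ ranges over the contracts with $u_0\le U(\gamma)<\infty$, and $\alpha$ over the $\varepsilon$-responses to $\gamma$. Assumptions 2.1–2.3 are in force from now on. Our main result is the following.

**Theorem 2.4.** *For every $n\in\mathbb N\cup\{\infty\}$ the values $\overline V_n$ and $\underline V_n$ are equal. Their common value $V_n$ satisfies*
$$\lim_{n\to\infty}V_n=V_\infty.$$

If contracts with bounded bonus admit exact best responses, Lemma 3.1 below shows that $V_n$ is the usual value described in Section 1. Theorem 2.4 will be deduced from a statement about all contracts, optimal or not.

**Theorem 2.5.** *For every $K<\infty$ and $\varepsilon>0$ there is $n_0$ with the following property. Let $n,n'\ge n_0$, where $\infty$ is allowed, and let $(\gamma,\alpha)$ be a pair in model $n$ with $\xi\le K$. Then model $n'$ contains a pair $(\gamma',\alpha')$ with $\xi'\le K$ such that*
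$$|J^i(\gamma',\alpha')-J^i(\gamma,\alpha)|\le\varepsilon\quad(i=A,P),\qquad U(\gamma')\le U(\gamma)+\varepsilon.$$

**Remark 2.6.** The bonus may be arbitrarily expensive, but Theorem 2.4 fails if it is forbidden. Take Gaussian signals, $d=1$, $A=\{0,1\}$, $\theta_n=a$, $g_n=\hat Y_1$, $u_0=0$ and $f_n=-n^{-1}\int_0^1\alpha_t\,dt$, with $f_\infty=0$. Without a bonus, $\overline V_n=0$ for $n<\infty$, whereas $\overline V_\infty=1$ and $\underline V_\infty=0$.

## 3. Auxiliary lemmas

Call a pair $(\gamma,\alpha)$ *$\varepsilon$-feasible* if $U(\gamma)<\infty$ and $J^A(\gamma,\alpha)\ge\max(U(\gamma),u_0)-\varepsilon$. Let $V_n^\varepsilon$ be the supremum of $J^P$ over such pairs. Then $\underline V_n\le\overline V_n\le V_n^\varepsilon$.

**Lemma 3.1.** *For every $\delta\in(0,1)$ there are $\varepsilon>0$ and $K<\infty$ such that each model $n$ contains a contract $\gamma'$ with $\xi'\le K$, $U(\gamma')\ge u_0$, and*
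$$J^P(\gamma',\beta)\ge V_n^\varepsilon-\delta\quad\text{for every $\varepsilon$-response $\beta$ to $\gamma'$}.$$

*Proof.* The agent accepts a large constant bonus. Hence, by Assumption 2.3, there is $M_0$ with $1-M_0\le V_n^\varepsilon\le M_0$ for all $n$ and $\varepsilon$. Choose $M$ so that the truncation $\bar g$ of $g_n$ at $\pm M$ always satisfies $E^Q|g_n-\bar g|\le\delta/4$. Put $b=2M+M_0+2$ and choose $x_0$ with $\Phi(x_0)\ge b$. Let $w$ be the modulus of continuity of $\Phi$ on $[0,x_0+b]$. Choose $\eta\in(0,1)$ with $2\eta+w(\eta b)\le\delta/4$, and set $\varepsilon=\eta^2$.

Take an $\varepsilon$-feasible pair $(\gamma,\alpha)$ with $J^P(\gamma,\alpha)\ge V_n^\varepsilon-\delta/4$. Define
$$\Phi_\eta(x)=\min(\Phi(x),x/\eta),\qquad G=\bar g-\Phi_\eta(\xi),\qquad \xi'=\xi+\eta(G+M+M_0+2).$$
Let $\gamma'$ be $\gamma$ with bonus $\xi'$. This is a contract, because $G$ does not involve the agent's actions. We have
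$$0\le\xi'\le(\xi-\eta\Phi(\xi))^++\eta b\le K,\tag{3.1}$$
where $K=\sup_x(x-\eta\Phi(x))^++\eta b<\infty$.

Each strategy $\beta$ induces the same law under $\gamma$ and $\gamma'$. Writing $E^\beta$ for the corresponding expectation, we get
$$J^A(\gamma',\beta)=J^A(\gamma,\beta)+\eta(E^\beta G+M+M_0+2).\tag{3.2}$$
Since $E^\alpha G\ge J^P(\gamma,\alpha)-\delta/4\ge-M_0-1$, it follows that $U(\gamma')\ge u_0-\varepsilon+\eta\ge u_0$.

Let $\beta$ be an $\varepsilon$-response to $\gamma'$. Then $J^A(\gamma',\beta)\ge J^A(\gamma',\alpha)-\varepsilon$ and $J^A(\gamma,\beta)\le J^A(\gamma,\alpha)+\varepsilon$. By (3.2),
$$E^\beta G\ge E^\alpha G-2\eta.$$

Next we check that $\Phi(\xi')\le\Phi_\eta(\xi)+w(\eta b)$. If $\eta\Phi(\xi)\ge\xi$, then $\xi'\le\eta b$ by (3.1). Otherwise $\Phi_\eta(\xi)=\Phi(\xi)$, and (3.1) gives $\xi'\le\xi$ when $\xi\ge x_0$ and $\xi'\le\xi+\eta b$ when $\xi<x_0$. The inequality holds in each case. Therefore
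$$J^P(\gamma',\beta)\ge E^\beta G-\delta/4-w(\eta b)\ge J^P(\gamma,\alpha)-\delta/2-2\eta-w(\eta b)\ge V_n^\varepsilon-\delta.\qquad\square$$

We turn to the preparation of Theorem 2.5. Two standard facts will be used.

**(F1)** Let $M^j$ be martingales starting at zero, with jumps bounded by constants that tend to zero. Suppose their predictable quadratic variations are uniformly bounded and tight with continuous limit points. Then $M^j$ is tight with continuous limit points, and $\sup_jE|M^j_1|^4<\infty$. If $X^j$ is adapted and $(M^j,\langle M^j\rangle,X^j)$ converges in law to a continuous process $(M,\Xi,X)$, then $M$ is a martingale with quadratic variation $\Xi$ in the filtration generated by $(M,\Xi,X)$. See [14], Theorem VI.4.13 and Section IX.1.

**(F2)** On a Polish space with a probability measure, each finitely valued Borel function is a limit in probability of almost everywhere continuous functions with values in the same finite set. Indeed, the continuity sets form an algebra which generates the Borel $\sigma$-field.

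Call a model $n<\infty$ *linear* if $|S_n|\le\lambda_n\sqrt n$ with $\kappa\lambda_n\le1/2$, and $\mu_n^v=(1+v\cdot S_n/\sqrt n)\mu_n$ for all $|v|\le\kappa$. The Brownian model is linear with $\lambda_\infty=0$. In a linear model $dQ/dP_n=L_1$, where $L$ is the stochastic exponential of $\int\vartheta\cdot dY$. Until further notice, $E$ denotes expectation under the reference measure $P_n$.

**Lemma 3.2.** *In a linear model, let $\vartheta,\vartheta'$ be controls bounded by $\kappa$, with exponentials $L,L'$. For a constant $c=c(\kappa)$,*
$$EL_1^4\le c,\qquad E|L_1-L_1'|^2\le c\Big(E\int_0^1|\vartheta-\vartheta'|^2dt\Big)^{1/2},\tag{3.3}$$
$$E\Big|\log L_1-\int_0^1\vartheta\cdot dY+\frac12\int_0^1|\vartheta|^2dt\Big|\le c\lambda_n.\tag{3.4}$$
*The same holds for a Brownian motion of any dimension in any filtration.*

*Proof.* For $n<\infty$ we have $L_1=\prod_k(1+z_k)$, where $z_k=\vartheta_{k/n}\cdot\Delta Y_{k/n}$. Each $z_k$ has conditional mean zero and conditional variance $|\vartheta_{k/n}|^2/n$, and $|z_k|\le\kappa\lambda_n$. Hence the conditional mean of $(1+z_k)^4$ is at most $1+11\kappa^2/n$, which gives the first bound.

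Also $|\log(1+z_k)-z_k+z_k^2/2|\le|z_k|^3$ and $\sum_kE|z_k|^3\le\kappa^3\lambda_n$. The martingale sum $\sum_k(z_k^2-|\vartheta_{k/n}|^2/n)$ has second moment at most $\kappa^4\lambda_n^2$. This proves (3.4). For Brownian motion the first bound is standard and the left side of (3.4) is zero.

In both cases,
$$L-L'=\int(L_--L'_-)\,\vartheta\cdot dY+\int L'_-(\vartheta-\vartheta')\cdot dY.$$
By the isometry, the Cauchy–Schwarz inequality and the first bound, the second integral has second moment at most $c(E\int|\vartheta-\vartheta'|^2dt)^{1/2}$. Gronwall's inequality completes the proof. $\square$

Call the family of models *regular* if the following conditions hold for $n=\infty$ and all large $n$.

- The models are linear, and $\lambda_n\to0$.
- The sets $A$ and $C$ are finite, and $\theta_n=\theta(t,\hat Y,\rho,c,a)$ for one continuous nonanticipative $\theta$ bounded by $\kappa$.
- Contracts are triples $(\pi,\sigma,\zeta)$, and $J=(J^A,J^P)$ equals $E^QF(\hat Y,\rho,\sigma,\zeta)$ for one bounded continuous function $F=(F^A,F^P)$.

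By (F1), the laws of $\hat Y$ in linear models with $\lambda_n\to0$ are tight. Continuous data are uniformly continuous when the path ranges over a compact set. We refer to these two facts together as *uniform continuity*.

**Lemma 3.3.** *It suffices to prove Theorem 2.5 for regular families.*

*Proof.* Fix $K$. We modify the models without changing the spaces $\Omega_n$. Each modification changes $J^A$ and $J^P$ by an arbitrarily small amount, uniformly over contracts with $\xi\le K$, over strategies, and over all large $n$ including $\infty$.

First, by Assumption 2.3 we may truncate $f_n$ and $g_n$ at a large level. All payoffs are now bounded.

Second, choose $\delta_n\to0$ such that $\int|S_n|^2\mathbb I_{|S_n|>\delta_n\sqrt n}\,d\mu_n\to0$. Center and normalize $S_n\mathbb I_{|S_n|\le\delta_n\sqrt n}$ to obtain $\tilde S_n$ with mean zero and identity covariance. Then $\|\tilde S_n-S_n\|_{L^2(\mu_n)}\to0$, and $|\tilde S_n|\le\lambda_n\sqrt n$ with $\lambda_n\to0$. Let $\tilde\mu_n^v=(1+v\cdot\tilde S_n/\sqrt n)\mu_n$. Since $|\sqrt{1+z}-1-z/2|\le z^2$ for $|z|\le1/2$, condition (2.1) gives
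$$h_n:=\sup_{v\in\Theta}\int\big(\sqrt{d\mu_n^v}-\sqrt{d\tilde\mu_n^v}\big)^2=o(1/n).$$
Integrate out the signals one at a time. The Hellinger affinity between $Q$ and its analogue for $\tilde\mu_n^v$ is then seen to be at least $(1-h_n/2)^n$, for every pair $(\gamma,\alpha)$. So their total variation distance tends to zero uniformly, and we may pass to the linear models.

Third, take the functions of Assumption 2.2 with tolerance $\delta$, and truncate $f,g$ at the level chosen above. Evaluate them at the random walk built from $\tilde S_n$. By Doob's inequality, the uniform distance between this walk and the original one tends to zero in probability. For large $n$, the old and new data therefore differ by at most $2\delta$ outside an event of probability $2\delta$. By (3.3) the payoffs change by $O(\delta^{1/4})$.

Finally, choose finite $\delta$-nets in $A$ and $C$. Rounding $\pi$, $\alpha$ or both to these nets moves $\rho$ by at most $2\delta$ in the Wasserstein metric. By uniform continuity and (3.3), the payoffs change by an amount that tends to zero with $\delta$, uniformly. In particular, rounding the contract or restricting the agent to the net changes $U$ uniformly little. Thus the assertion for all finite nets implies the assertion for $A$ and $C$. To obtain a regular family, replace $Z$ by $Z\times[0,K]$ and regard $\xi$ as part of $\zeta$. $\square$

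For the rest of this section fix a regular family. Put $\Lambda=C\times A$. A *label* $\ell=(c_\ell,a_\ell)\in\Lambda$ consists of a decision of the principal and an action recommended to the agent.

**Definition 3.4.** A *relaxed contract* $\Gamma$ consists of a filtered probability space satisfying the usual conditions, together with:

- a Brownian motion $B=(B^\ell)_{\ell\in\Lambda}$ in this filtration, with values in $(\mathbb R^d)^\Lambda$;
- a predictable probability vector $m_t=(m_t^\ell)_{\ell\in\Lambda}$;
- a stopping time $\sigma\le1$ and an $\mathcal F_1$-measurable $\zeta\in Z$.

A *strategy* against $\Gamma$ is a predictable family $q_t(\ell,\cdot)$ of probability vectors on $A$. Set
$$Y=\sum_\ell\int\sqrt{m^\ell}\,dB^\ell,\qquad \rho^q=dt\sum_{\ell,a}m_t^\ell\,q_t(\ell,a)\,\delta_{(c_\ell,a)},$$
$$\vartheta_t^{q,\ell}=\mathbb I_{t\le\sigma}\sqrt{m_t^\ell}\sum_aq_t(\ell,a)\,\theta(t,Y,\rho^q,c_\ell,a).$$
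Let $L^q$ be the terminal value of the stochastic exponential of $\int\vartheta^q\cdot dB$, and put
$$J(\Gamma,q)=E[L^qF(Y,\rho^q,\sigma,\zeta)],\qquad U(\Gamma)=\sup_qJ^A(\Gamma,q).$$
The *obedient* strategy is $q^\circ_t(\ell,\cdot)=\delta_{a_\ell}$.

Observe that $Y$ is a Brownian motion and $|\vartheta^q|\le\kappa$.

A *step strategy* is given by a deterministic grid $0=s_0<\dots<s_p=1$ and random maps $\phi_i:\Lambda\to A$, $0\le i<p$. Here $\phi_0$ is deterministic and $\phi_i$ is $\mathcal F_{s_i-}$-measurable. The strategy is $q_t(\ell,\cdot)=\delta_{\phi_i(\ell)}$ on $(s_i,s_{i+1}]$. The sequence $\phi=(\phi_i)$ has finitely many possible values $\psi$. For a deterministic $\psi$ put $H_\psi=L^\psi F^A(Y,\rho^\psi,\sigma,\zeta)$. By the local property of stochastic integrals,
$$J^A(\Gamma,\phi)=\sum_\psi E[\mathbb I_{\phi=\psi}H_\psi].\tag{3.5}$$

**Lemma 3.5.** *$U(\Gamma)$ is the supremum of $J^A(\Gamma,\cdot)$ over step strategies. It does not change if an independent random element is added to $\mathcal F_0$.*

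*Proof.* Fix $q$ and $k\in\mathbb N$. For $i\ge1$, average $q$ over $((i-1)/k,i/k]$ and round the result to probability vectors $\bar q(\ell,\cdot)$ with entries in $k^{-1}\mathbb Z$. Split $(i/k,(i+1)/k]$ into $k$ equal parts, and answer label $\ell$ by action $a$ on $k\bar q(\ell,a)$ of them. Use a fixed action on $(0,1/k]$. This defines step strategies $q^k$ such that $q^k\to q$ weakly in $L^2([0,1])$ for each $\omega$. Consequently, for each $\omega$, we have $\rho^{q^k}\to\rho^q$ and $\vartheta^{q^k}\to\vartheta^q$ weakly in $L^2([0,1])$.

Put $G=F^A(Y,\rho^q,\sigma,\zeta)$. By (3.3) and bounded convergence, it suffices to prove that $E[L^{q^k}G]\to E[L^qG]$. Let $Q=L^qP$, and let $B^Q=B-\int\vartheta^qdt$, which is a $Q$-Brownian motion. The bounded martingale $E^Q[G|\mathcal F_t]$ has covariation $\int z\,dt$ with $B^Q$, where $E^Q\int_0^1|z|^2dt<\infty$.

The ratio $L^{q^k}/L^q$ is the terminal value of the stochastic exponential of $\int(\vartheta^{q^k}-\vartheta^q)\cdot dB^Q$. Therefore
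$$E[L^{q^k}G]-E[L^qG]=E^Q\Big[\frac{L^{q^k}}{L^q}\int_0^1(\vartheta_t^{q^k}-\vartheta_t^q)\cdot z_t\,dt\Big].$$
The ratio is bounded in $L^2(Q)$. The integral tends to zero almost surely and is dominated by $2\kappa\|z\|_{L^2([0,1])}$, so it tends to zero in $L^2(Q)$. This proves the first assertion. The second follows by conditioning on the added element in (3.5). $\square$

**Lemma 3.6.** *Let $\bar B$ be a Brownian motion in a filtration $(\mathcal F_t)$.*

*(i) Let $r_0\le\dots\le r_k$, and let $D_i$ be finitely valued and $\mathcal F_{r_i}$-measurable. Let $R=(R_0,\dots,R_k)$ consist of independent uniform variables, independent of $\mathcal F_1$. There are independent uniform variables $T_0,\dots,T_k$, independent of $\bar B$, such that $T_i$ is $\mathcal F_{r_i}\vee\sigma(R)$-measurable and*
$$D_i=u_i(\bar B_{\cdot\wedge r_i},T_0,\dots,T_i)\quad\text{a.s.}$$
*for Borel functions $u_i$.*

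*(ii) Let $\Gamma$ be a relaxed contract in this filtration. Suppose that $B$ consists of coordinates of $\bar B$, and that $(m,\sigma,\zeta)$ is also a relaxed contract in the filtration generated by $\bar B$. Then $U(\Gamma)$ is the same in the two filtrations.*

*Proof.* (i) Order the values of $D_i$. Suppose $T_0,\dots,T_{i-1}$ have been constructed using $R_0,\dots,R_{i-1}$. Let $p_i$ be the conditional law of $D_i$ given $(\bar B_{\cdot\wedge r_i},T_0,\dots,T_{i-1})$. The increments of $\bar B$ after $r_i$ are independent of $\mathcal F_{r_i}\vee\sigma(R)$. Hence $p_i$ is also the conditional law given $(\bar B,T_0,\dots,T_{i-1})$. The variable
$$T_i=\sum_{u<D_i}p_i(u)+R_i\,p_i(D_i)$$
is then conditionally uniform, and $D_i$ is the $T_i$-quantile of $p_i$.

(ii) Apply (i) to the decisions $\phi_i$ of a step strategy. Each $H_\psi$ is a function of $\bar B$. Conditioning on $(T_i)$ in (3.5) expresses the payoff as an average of payoffs of strategies predictable for the filtration of $\bar B$. Now use Lemma 3.5. $\square$

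**Definition 3.7.** A relaxed contract is *simple* if it has the following form. It is defined on the Wiener space of $\bar B=(B,B^0)$, where $B^0$ is an additional $d$-dimensional Brownian motion. For some grid $t_i=i/N$, the process $m$ has a constant value $m_i$ on $(t_i,t_{i+1}]$, and $\sigma$ takes values in the grid. The variables $m_i$ and $\mathbb I_{\sigma\le t_i}$ are functions of $\bar B_{\cdot\wedge t_i}$, and $\zeta$ is a function of $\bar B$. All these functions are finitely valued and almost everywhere continuous.

**Lemma 3.8.** *For every relaxed contract $\Gamma$ and $\varepsilon>0$ there is a simple contract $\Gamma'$ with*
$$|J(\Gamma',q^\circ)-J(\Gamma,q^\circ)|\le\varepsilon,\qquad U(\Gamma')\le U(\Gamma)+\varepsilon.$$

*Proof.* We begin with two stability properties. Suppose that $\Gamma^k$ and $\Gamma$ have the same filtration and the same $B$. Suppose also that $\int_0^1|m^k-m|dt\to0$, $\sigma^k\to\sigma$ and $\zeta^k\to\zeta$ in probability. Then
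$$\sup_q|J(\Gamma^k,q)-J(\Gamma,q)|\to0.\tag{3.6}$$
Indeed, $Y^k\to Y$ uniformly in probability by Doob's inequality. The total variation distance between the two measures $\rho^q$ is at most a constant times $\int|m^k-m|dt$, for every $q$. Uniform continuity gives $\sup_qE\int|\vartheta^{k,q}-\vartheta^q|^2dt\to0$, and (3.3) applies. The same argument shows that changing a strategy on $(1-1/N,1]$ changes $J$ by at most a number $w_N$, where $w_N\to0$ independently of the contract.

Now fix a large $N$. For $i\ge2$, let $m_i'$ be the average of $m$ over $(t_{i-2},t_{i-1}]$, rounded to a finite $1/N$-net of probability vectors. Take $m_0'$ and $m_1'$ deterministic. Let $m'=m'_i$ on $(t_i,t_{i+1}]$, let $\sigma'=\min(1,(\lceil N\sigma\rceil+1)/N)$, and let $\zeta'$ be $\zeta$ rounded to a finite $1/N$-net. Call the resulting relaxed contract $\Gamma_1$. By (3.6), its payoffs are uniformly close to those of $\Gamma$ when $N$ is large.

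For $0\le i\le N-2$ the variable
$$D_i=(m'_{i+1},\mathbb I_{\sigma'\le t_{i+1}})$$
is $\mathcal F_{t_i}$-measurable. Put $D_{N-1}=\zeta'$. Apply Lemma 3.6(i) to $B$, with $r_i=t_i$ for $i\le N-2$ and $r_{N-1}=1$.

Construct a Brownian motion $B^0$, independent of $B$, whose first coordinate has over $(t_i,t_{i+1}]$ the increment obtained from $T_i$ by the Gaussian quantile transform. This requires additional independent Brownian bridges and coordinates, which we include in $R$. Let $(\mathcal G_t)$ be the usual filtration of $\bar B=(B,B^0)$. Each $D_i$ is $\mathcal G_{t_{i+1}}$-measurable. Hence $(m',\sigma',\zeta')$ defines a relaxed contract $\Gamma_2$ in this filtration, and $J(\Gamma_2,q^\circ)=J(\Gamma_1,q^\circ)$.

For $t\le t_{N-1}$, the path $\bar B_{\cdot\wedge t}$ is $\mathcal F_t\vee\sigma(R)$-measurable. A step strategy against $\Gamma_2$ which is deterministic after $t_{N-1}$ is therefore a strategy against $\Gamma_1$ in the filtration enlarged by $R$. Its payoff is the same in both cases. This follows from (3.5), since the stochastic integrals in $H_\psi$ are limits of the same Riemann sums. Lemma 3.5 gives
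$$U(\Gamma_2)\le U(\Gamma_1)+w_N.$$

Finally, use (F2) to approximate each $D_i$ by an almost everywhere continuous function of $\bar B_{\cdot\wedge t_{i+1}}$. Define termination as the first grid point at which the corresponding indicator equals one, and as $1$ if there is none. The result is a simple contract, and (3.6) completes the proof. $\square$

## 4. Proof of main results

In the next two lemmas the family of models is regular, and $n_j\to\infty$ is a sequence in which the value $\infty$ is allowed. Martingales in a discrete model are interpolated linearly when regarded as random continuous paths. The interpolation errors below tend to zero uniformly.

**Lemma 4.1.** *Let $(\gamma_j,\alpha_j)$ be a pair in model $n_j$. There are a subsequence and a relaxed contract $\Gamma$ such that, along the subsequence,*
$$J(\gamma_j,\alpha_j)\to J(\Gamma,q^\circ),\qquad U(\Gamma)\le\liminf_jU(\gamma_j).$$

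*Proof.* Let $\ell^j_t\in\Lambda$ be the pair formed by the principal's decision under $\gamma_j$ and the action prescribed by $\alpha_j$. This process is a function of the signals. The agent can therefore compute it even when he does not follow $\alpha_j$. Define
$$\tau_t^{j,\ell}=\int_0^t\mathbb I_{\ell^j_s=\ell}\,ds,\qquad W_t^{j,\ell}=\int_0^t\mathbb I_{\ell^j_s=\ell}\,dY^j_s,\qquad \chi_t^j=(t-\sigma_j)^+,$$
and put $X^j=(\tau^j,W^j,\chi^j)$. Under $P_{n_j}$, the $W^{j,\ell}$ are orthogonal martingales with jumps at most $\lambda_{n_j}$. At dates, $\langle W^{j,\ell}\rangle=\tau^{j,\ell}\mathrm{Id}$.

By (F1), along a subsequence $(X^j,\zeta_j)$ converges in law to $(X,\zeta)$, where $X=(\tau,W,\chi)$. The $W^\ell$ are continuous orthogonal martingales in the filtration of $X$, and $\langle W^\ell\rangle=\tau^\ell\mathrm{Id}$. Also $\chi_t=(t-\sigma)^+$ for some $\sigma\in[0,1]$.

Let $B'$ be a Brownian motion in $(\mathbb R^d)^\Lambda$ independent of $(X,\zeta)$. Take the usual filtration of $(X,B')$ and add $\zeta$ to $\mathcal F_1$. Then $\sigma$ is a stopping time. Since the $\tau^\ell$ are nondecreasing and $\sum_\ell\tau_t^\ell=t$, we have $\tau=\int m\,dt$ for a predictable probability vector $m$. By Lévy's theorem,
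$$B^\ell=\int\mathbb I_{m^\ell>0}(m^\ell)^{-1/2}dW^\ell+\int\mathbb I_{m^\ell=0}\,dB'^\ell$$
defines a Brownian motion $B$, and $W^\ell=\int\sqrt{m^\ell}\,dB^\ell$. This is our relaxed contract $\Gamma$.

Fix a grid $(s_i)$ and a deterministic step strategy $\psi$. In model $n_j$, consider the strategy which uses the action $\psi_i(\ell_t^j)$ when $s_i<[t]\le s_{i+1}$, with $i=0$ when $[t]=0$. Let $\rho^{j,\psi}$ be its history and $L^{j,\psi}$ its density. We claim that
$$(X^j,\zeta_j,\rho^{j,\psi},L^{j,\psi})\Rightarrow(X,\zeta,\rho^\psi,L^\psi).\tag{4.1}$$

We have $\hat Y^j=\sum_\ell W^{j,\ell}$ and $\sigma_j=1-\chi^j_1$. Up to $O(1/n_j)$ in total variation, $\rho^{j,\psi}$ is the same continuous function of $\tau^j$ as $\rho^\psi$ is of $\tau$. It remains to treat the density.

Refine $(s_i)$ to a grid of mesh at most $\delta$. Suppose $[t]$ lies in a cell $(r,r']\subset(s_i,s_{i+1}]$ of the refined grid and $\ell^j_t=\ell$. Replace the drift at time $t$ by
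$$h^j_{r,\ell}=(1-\chi_r^j/\delta)^+\,\theta(r,\hat Y^j,\rho^{j,\psi},c_\ell,\psi_i(\ell)).$$
The new drift is a control. By uniform continuity, its distance from the old one in $L^2(dt\otimes P_{n_j})$ tends to zero as $j\to\infty$ and then $\delta\to0$. The same is true of the corresponding replacement in $\Gamma$. By (3.4), the logarithm of the new density differs by a term tending to zero in probability from
$$\sum_{r,\ell}\Big(h^j_{r,\ell}\cdot(W_{r'}^{j,\ell}-W_r^{j,\ell})-\frac12|h^j_{r,\ell}|^2(\tau_{r'}^{j,\ell}-\tau_r^{j,\ell})\Big).$$
This expression converges jointly with $(X^j,\zeta_j)$ to its analogue in $\Gamma$. Letting $\delta\to0$ and using (3.3) proves (4.1); see [3], Theorem 3.2.

The densities are uniformly integrable by (3.3). Taking $\psi_i(\ell)=a_\ell$ in (4.1), we obtain $J(\gamma_j,\alpha_j)\to J(\Gamma,q^\circ)$.

Now let $\varepsilon>0$. By Lemma 3.5 there is a step strategy $\phi$ with $J^A(\Gamma,\phi)>U(\Gamma)-\varepsilon$. The variables $H_\psi$ depend only on $(X,\zeta)$. By conditioning on $B'$ in (3.5), we may therefore assume that $\phi_i$ is a function of $X_{\cdot\wedge s_i}$. By (F2), we may also assume that this function is almost everywhere continuous.

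In model $n_j$, let the agent answer the label $\ell^j_t$ by the map $\phi_i(X^j_{\cdot\wedge s_i})$ when $s_i<[t]\le s_{i+1}$. This is a strategy, since $X^j_{\cdot\wedge s_i}$ is known at the date $[t]$. Its payoff is
$$\sum_\psi E\big[\mathbb I_{\phi(X^j)=\psi}\,L^{j,\psi}F^A(\hat Y^j,\rho^{j,\psi},\sigma_j,\zeta_j)\big].$$
By (4.1) and (3.5), this converges to $J^A(\Gamma,\phi)$. Hence $\liminf_jU(\gamma_j)\ge U(\Gamma)-\varepsilon$. $\square$

**Lemma 4.2.** *For every simple contract $\Gamma$ there are pairs $(\gamma_j,\alpha_j)$ in the models $n_j$ such that*
$$J(\gamma_j,\alpha_j)\to J(\Gamma,q^\circ),\qquad \limsup_jU(\gamma_j)\le U(\Gamma).$$

*Proof.* Add a label $0$, corresponding to $B^0$, and write $\bar\Lambda=\Lambda\cup\{0\}$. Give it an arbitrary pair $(c_0,a_0)$ and the weight $m^0=0$. Choose integers $k_j\to\infty$ such that $k_j^2/n_j\to0$ and $k_j\lambda_{n_j}^2\to0$.

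We construct a label process $\ell^j$, weights $m^j$, and a process $\bar B^j=(B^{j,\ell})_{\ell\in\bar\Lambda}$ successively on the blocks $\{t:t_i<[t]\le t_{i+1}\}$. Times with $[t]=0$ are assigned to the first block and are given the label $0$. On block $i$ put
$$m_t^{j,\ell}=\Big(1-\frac1{k_j}\Big)m_i^\ell(\bar B^j_{\cdot\wedge t_i})+\frac1{k_j|\bar\Lambda|}.$$
Divide $(t_i,t_{i+1}]$ into $k_j$ equal cells. Divide each cell into consecutive intervals, one for each label, with lengths proportional to these weights. Let $\ell_t^j$ be the label of the interval containing $[t]$, and set
$$B_t^{j,\ell}=\int_0^t\mathbb I_{\ell_s^j=\ell}\,(m_s^{j,\ell})^{-1/2}\,dY_s^j.$$
The path $\bar B^j_{\cdot\wedge t_i}$ is determined by earlier blocks, so $\ell^j$ and $m^j$ are controls.

The contract $\gamma_j$ uses the decision $c_{\ell^j_t}$, terminates at the first date $\sigma_j\ge\sigma(\bar B^j)$, and has terminal decision $\zeta_j=\zeta(\bar B^j)$. The strategy $\alpha_j$ uses the action $a_{\ell^j_t}$.

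Each interval above is rounded by at most $2/n_j$, and each weight is at least $1/(k_j|\bar\Lambda|)$. Thus, for every $\ell$ and every history,
$$\sup_t\Big|\int_0^t\frac{\mathbb I_{\ell_s^j=\ell}}{m_s^{j,\ell}}\,ds-t\Big|=O\Big(\frac1{k_j}+\frac{k_j^2}{n_j}\Big).\tag{4.2}$$

Let $\beta^j$ be any strategy against $\gamma_j$. From now on we work under its law $Q_j$. Write $\rho^j$ and $\vartheta^j$ for its history and drift, and put
$$\nu_t^j(\ell,a)=\int_0^t\frac{\mathbb I_{\ell_s^j=\ell,\ \beta^j_s=a}}{m_s^{j,\ell}}\,ds.$$
In a discrete linear model, the increment of $Y^j$ over a period has conditional $Q_j$-mean $\vartheta^j/n_j$. Its conditional covariance is $(\mathrm{Id}+o(1))/n_j$, uniformly. For $n_j=\infty$ the corresponding statement is Girsanov's theorem. Hence, at dates,
$$B_t^{j,\ell}=M_t^{j,\ell}+\sum_a\int_0^t\mathbb I_{s\le\sigma_j}\sqrt{m_s^{j,\ell}}\;\theta([s],\hat Y^j,\rho^j,c_\ell,a)\,d\nu_s^j(\ell,a),\tag{4.3}$$
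where $M^j$ is a $Q_j$-martingale. Its components with different labels are orthogonal. By (4.2), $\langle M^j\rangle_t\to t\,\mathrm{Id}$ uniformly. Its jumps are $O(\sqrt{k_j}(\lambda_{n_j}+1/n_j))$, which tends to zero.

By (F1), (4.2) and (4.3), the sequence $(M^j,\bar B^j,\nu^j)$ is tight. Consider a subsequence converging in law to $(M,\bar B,\nu)$, defined on a space with probability measure $Q$. Let $(\mathcal H_t)$ be the usual filtration of the limit. By (F1), $M$ is an $(\mathcal H_t)$-Brownian motion. By (4.2), $d\nu_t(\ell,a)=q_t(\ell,a)\,dt$ for predictable probability vectors $q_t(\ell,\cdot)$.

The process $\bar B-M$ is adapted and Lipschitz, with a deterministic constant. By Girsanov's theorem, the law of $\bar B$ is equivalent to Wiener measure. The functions $m_i,\sigma,\zeta$ are therefore almost surely continuous at $\bar B$.

Use the Skorohod representation theorem to make the convergence almost sure. Then the block weights, $\sigma_j$ and $\zeta_j$ converge to $m_i(\bar B)$, $\sigma(\bar B)$ and $\zeta(\bar B)$. We have
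$$\hat Y^j=\sum_\ell\int\sqrt{m^{j,\ell}}\,dB^{j,\ell},\qquad \rho^j=\sum_{\ell,a}m_t^{j,\ell}\,d\nu_t^j(\ell,a)\,\delta_{(c_\ell,a)}.$$
The weights are constant on each of the $N$ blocks, so $\hat Y^j\to Y$ and $\rho^j\to\rho^q$, with the notation of Definition 3.4. The integrands in (4.3) converge uniformly outside any neighborhood of the grid points. Passing to the limit gives
$$B=(M^\ell)_{\ell\in\Lambda}+\int\vartheta^q\,dt,\qquad B^0=M^0.$$
Moreover, $J(\gamma_j,\beta^j)\to E^QF(Y,\rho^q,\sigma,\zeta)$.

Remove the drift by Girsanov's theorem. We obtain a measure $P$ under which $\bar B$ is an $(\mathcal H_t)$-Brownian motion and $dQ/dP=L^q$. The limiting payoff is thus the payoff of $q$ against $\Gamma$ in the larger filtration $(\mathcal H_t)$. By Lemma 3.6(ii), its first coordinate is at most $U(\Gamma)$.

This argument applies to every subsequence. Taking $\beta^j$ to be $1/j$-responses proves $\limsup_jU(\gamma_j)\le U(\Gamma)$. If $\beta^j=\alpha_j$, then $q=q^\circ$ in every limit, and the limiting payoff is $J(\Gamma,q^\circ)$. $\square$

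*Proof of Theorem 2.5.* By Lemma 3.3 we may assume that the family is regular. Suppose the assertion fails for some $\varepsilon$. Then there are $n_j,n_j'\to\infty$ and pairs $(\gamma_j,\alpha_j)$ in the models $n_j$ which have no counterpart in the models $n_j'$.

Pass to a subsequence and take $\Gamma$ from Lemma 4.1. Approximate it by a simple contract using Lemma 3.8, with tolerance $\varepsilon/2$. Implement this contract in the models $n_j'$ by Lemma 4.2. The resulting pairs satisfy
$$\limsup_j|J(\gamma_j',\alpha_j')-J(\gamma_j,\alpha_j)|\le\varepsilon/2$$
and
$$\limsup_jU(\gamma_j')\le U(\Gamma)+\varepsilon/2\le\liminf_jU(\gamma_j)+\varepsilon/2.$$
For large $j$ they are counterparts, which is a contradiction. $\square$

*Proof of Theorem 2.4.* Fix $\delta\in(0,1)$ and take $\varepsilon,K$ from Lemma 3.1. For every $n$,
$$V_n^\varepsilon-\delta\le\underline V_n\le\overline V_n\le V_n^\varepsilon.\tag{4.4}$$
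Since $\delta$ is arbitrary, $\underline V_n=\overline V_n$.

In model $n$, take the contract from Lemma 3.1 and an $\varepsilon/3$-response to it. This pair is $\varepsilon/3$-feasible, its bonus is at most $K$, and it gives the principal at least $V_n-\delta$. Apply Theorem 2.5 with tolerance $\min(\varepsilon/3,\delta)$. For $n,n'\ge n_0$, the counterpart in model $n'$ is $\varepsilon$-feasible and gives the principal at least $V_n-2\delta$. By (4.4),
$$V_{n'}\ge V_{n'}^\varepsilon-\delta\ge V_n-3\delta.$$
Taking first $n'=\infty$ and then $n=\infty$, we obtain $|V_n-V_\infty|\le3\delta$ for all $n\ge n_0$. $\square$

## 5. Applications to hidden savings and persistent effort

We now consider a model with two hidden states. The principal pays a wage $c_t\in[0,\bar c]$ until termination and a final sum $\zeta\in[0,\bar\zeta]$. The agent privately chooses effort $e_t\in[0,1]$ and consumption $z_t\in[0,\bar z]$. Given a continuous kernel $k$ and an interest rate $r\ge0$, his productivity and final savings are
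$$b_t=e_t+\int_0^{[t]}k([t]-s)\,e_s\,ds,\qquad w=\int_0^\sigma e^{r(1-s)}(c_s-z_s)\,ds.$$

In the $n$-period model, output evolves by
$$X_{i/n}-X_{(i-1)/n}=\mathbb I_{i/n\le\sigma}\frac{b_{i/n}}n+\frac{\eta_i}{\sqrt n},\qquad X_0=0,$$
and is interpolated linearly. The $\eta_i$ are i.i.d. with mean zero and finite variance $\varsigma^2$. They have an absolutely continuous density $p$ with finite Fisher information $I=\int(p')^2/p$. Contracts and strategies depend on past output. The agent and the principal receive, respectively,
$$\int_0^\sigma e^{-rt}u(z_t,e_t)\,dt+\bar u(w+\zeta,\sigma)+\xi$$
and
$$\int_0^\sigma e^{-rt}(dX_t-c_t\,dt)-e^{-r}\zeta-\Phi(\xi).$$
The functions $u$ and $\bar u$ are continuous, and $\Phi$ is as in Assumption 2.3. No concavity is required.

Let $V_n$ be the principal's value. For $s>0$, let $V(s)$ be her value in continuous time when $dX_t=\mathbb I_{t\le\sigma}b_t\,dt+s\,dW_t$.

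**Theorem 5.1.** $\displaystyle\lim_{n\to\infty}V_n=V(I^{-1/2})$.

*Proof.* Take as signals $x_i=\sqrt n(X_{i/n}-X_{(i-1)/n})$, so that $E_n=\mathbb R$ and $\mu_n(dx)=p(x)\,dx$. Put $S^1=-I^{-1/2}p'/p$, with $S^1=0$ where $p=0$. Under $\mu_n$ this variable has mean zero and variance one. Integration by parts shows that its covariance with $x$ is $I^{-1/2}$. Hence
$$x=I^{-1/2}S^1(x)+\varsigma_0S^2(x),\qquad \varsigma_0^2=\varsigma^2-I^{-1},$$
where $S=(S^1,S^2)$ has mean zero and identity covariance. If $\varsigma_0=0$, the noise is Gaussian and we omit the second coordinate.

Let $\Theta=\{(v_1,0):|v_1|\le\kappa\}$ with $\kappa$ large, and let $\mu_n^v$ be the law of $\eta_1+v_1/\sqrt{nI}$. A location family with an absolutely continuous density and finite Fisher information is differentiable in quadratic mean, with score $-p'/p$; see [17], Corollary 12.2.1. Thus Assumption 2.1 holds.

The drift is $\theta=(\sqrt I\,b,0)$, and $X=I^{-1/2}\hat Y^1+\varsigma_0\hat Y^2$. The drift, the savings and the running payoffs are continuous functions of their arguments, since every measure in $\mathcal M$ has Lebesgue time marginal. Also
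$$\int_0^\sigma e^{-rt}dX_t=e^{-r\sigma}X_\sigma+r\int_0^\sigma e^{-rt}X_t\,dt$$
is continuous in $(\hat Y,\sigma)$. This verifies Assumption 2.2, after truncation. Productivity is bounded, so Doob's inequality bounds $E^Q\sup_tX_t^2$ uniformly. This verifies Assumption 2.3.

By Theorem 2.4, $V_n$ converges to the value of a Brownian model in which $Y^1$ has drift $\sqrt I\,b$ until termination and $Y^2$ has no drift. The term $\varsigma_0\int_0^\sigma e^{-rt}dY^2_t$ has expectation zero for every contract and strategy, so it can be omitted. What remains is the model defining $V(I^{-1/2})$, with an additional public Brownian motion $Y^2$.

To remove $Y^2$, consider discrete models with signals in $\mathbb R^2$ of law $N((v_1/\sqrt n,0),\mathrm{Id})$, and with output $I^{-1/2}\hat Y^1$. These models satisfy our assumptions in two ways: with $d=2$ and $S_n$ the whole signal, or with $d=1$ and $S_n$ its first coordinate. Their values do not depend on the description. By Theorem 2.4, the Brownian models with and without $Y^2$ therefore have the same value. $\square$

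**Remark 5.2.** The noise in the output converges to a Brownian motion with volatility $\varsigma$, but the limiting contract value is that of volatility $I^{-1/2}\le\varsigma$. The two volatilities agree only for Gaussian noise. The role of Fisher information was found in [21] for a stationary model without hidden states. Theorem 5.1 shows that it persists with hidden savings and an arbitrary continuous memory kernel.
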